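\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\A{\mathcal A}
\DeclareMathOperator{\tr}{tr}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{de}[lem]{Definition}
\newtheorem{ex}[lem]{Example}

\begin{document}
\title{Spectra of Schr\"odinger operators associated with confluent Pisot numbers and Arnoux--Rauzy words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study discrete Schr\"odinger operators whose potential is an aperiodic letter-to-letter image of a word with many palindromes. For every Arnoux--Rauzy subshift on $d$ letters, the spectrum is a Cantor set of zero Lebesgue measure, and it is purely singular continuous for every word of the subshift outside at most $d+1$ orbits. The possible exceptions are the infinite palindromic branches. For the word $u_\beta$ associated with a confluent Pisot number, and in particular for the Tribonacci word, there is no exception. In general exceptions do occur: we give an explicit Arnoux--Rauzy word whose operator has an eigenvalue. The same construction gives an eigenvalue for a coding of an irrational rotation by two intervals. Thus the absence of eigenvalues for all Sturmian potentials extends in full to neither of these two classes.
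\end{abstract}

\section{Introduction}

A two-sided infinite word $\omega$ over a finite alphabet $\A$, together with a function $V:\A\to\R$, defines the operator
$$
(H_\omega\psi)(k)=\psi(k+1)+\psi(k-1)+V(\omega_k)\psi(k)\qquad\text{on }\ell^2(\Z).
$$
For aperiodic words of low complexity this is the standard model of an electron in a one-dimensional quasicrystal. One expects the spectrum to be a Cantor set of zero measure, and its type to be singular continuous, for every $\omega$ in the subshift.

For Sturmian words both statements are theorems. The first is due to S\"ut\H{o}~\cite{Suto} for the Fibonacci word and to Bellissard, Iochum, Scoppola and Testard~\cite{BIST} in general. The second is due to Damanik, Killip and Lenz~\cite{DKL}. These proofs rest on bounds for a trace map which are particular to two letters. Eigenvalues have also been excluded on the whole subshift in a few related cases, such as quasi-Sturmian words~\cite{DLq} and the period doubling word~\cite{Dpd}. See~\cite{Dsurvey} for a survey.

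Less is known for the classical generalizations of Sturmian words, namely Arnoux--Rauzy words~\cite{AR} and codings of rotations and interval exchanges. Damanik and Lenz~\cite{DL} derived zero measure of the spectrum from a condition of Boshernitzan, which holds for almost all Arnoux--Rauzy subshifts, but not for all. Hof, Knill and Simon~\cite{HKS}, building on~\cite{JS}, used palindromes to exclude eigenvalues for a residual set of $\omega$. Under hypotheses that provide enough repetitions, eigenvalues are excluded for almost every $\omega$; see~\cite{DZ} for Arnoux--Rauzy words and~\cite{DP,Kam} for rotations. As far as we know, it has remained open in both classes whether they are absent for \emph{every} $\omega$, even for the Tribonacci word.

With the criterion of~\cite{HKS} as a motivation, Ambro\v z, Frougny, Mas\'akov\'a and Pelantov\'a~\cite{AFMP} studied palindromes in the words $u_\beta$ associated with simple Parry numbers. They showed that $u_\beta$ has infinitely many palindromes exactly when $\beta$ is a confluent Pisot number. They also described the \emph{infinite palindromic branches} of $u_\beta$, that is, the two-sided words of its subshift which are symmetric about a point.

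\medskip
In this paper we determine the spectral type for these words. We work in a class of subshifts, called confluent, which contains all Arnoux--Rauzy subshifts and the subshifts of all the words $u_\beta$ just mentioned. We first show that $H_\omega$ has no eigenvalue unless $\omega$ is an infinite palindromic branch (Theorem~\ref{t:noev}). On $d$ letters this leaves out at most $d+1$ orbits. We then show that for aperiodic potentials the spectrum is always a Cantor set of zero measure (Theorem~\ref{t:zero}). Neither result needs a hypothesis on the growth of the directive sequence or on the size of $V$.

The branches need a separate argument. For $u_\beta$ they have no eigenvalue either, so the spectrum is purely singular continuous on the whole subshift (Theorem~\ref{t:beta}). For other Arnoux--Rauzy words they may have one. Theorem~\ref{t:ex} gives an explicit example, and also shows that the potential
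$$
v(k)=\begin{cases}\lambda&\text{if }\operatorname{dist}(k\alpha,\Z)<1/\sqrt{21},\\0&\text{otherwise},\end{cases}
\qquad \alpha=\frac{9-\sqrt{21}}6,
$$
has an eigenvalue for all large $\lambda$. So the question above has a negative answer in both classes.

Our method is to view each palindrome as a reflection of the hyperbolic plane. Reflecting a solution in a palindrome is the idea of~\cite{JS,HKS}, and the link between reflections and trace identities goes back to Fricke. We show that a decaying solution forces the mirrors of nested palindromes to be nested as well. Convexity then takes the place of the trace bounds. The resulting monotonicity is a non-commutative counterpart of a norm estimate for Arnoux--Rauzy matrices due to Avila and Delecroix~\cite{AD}. The examples are inspired by the decimation of chains in~\cite{DM} and by the construction of wandering intervals in~\cite{CG,BHM}.

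\section{Preliminaries}

The reversal of a word $w$ is written $\widetilde w$, and the empty word is $\varepsilon$. We let the letter $\omega_k$ occupy the interval $[k,k+1]$ of the real line. An occurrence $\omega_p\cdots\omega_{q-1}$ is identified with $[p,q]$, and its \emph{center} is $(p+q)/2$. An occurrence of $\varepsilon$ is a \emph{cut}. The word $\omega$ is an \emph{infinite palindromic branch}, or simply a \emph{branch}, with center $\mu\in\frac12\Z$ if $\omega_k=\omega_{2\mu-1-k}$ for all $k$.

Fix $E\in\R$. A \emph{solution} is a real sequence $\psi$ with $H_\omega\psi=E\psi$, not necessarily square summable. Solutions form a plane. Put
$$
U_\psi(k)=\begin{pmatrix}\psi(k)\\ \psi(k-1)\end{pmatrix},\qquad
T(a)=\begin{pmatrix}E-V(a)&-1\\1&0\end{pmatrix},\qquad
F=\begin{pmatrix}0&1\\1&0\end{pmatrix},
$$
and $T(a_1\cdots a_n)=T(a_n)\cdots T(a_1)$. Then $U_\psi(q)=T(\omega_p\cdots\omega_{q-1})U_\psi(p)$. Since $FT(a)F=T(a)^{-1}$, we have $FT(w)F=T(\widetilde w)^{-1}$. Hence $FT(w)$ is an involution of determinant $-1$ whenever $w$ is a palindrome.

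Let $\Omega$ be a minimal subshift with an ergodic measure $\nu$, and let $L(E)=\lim\frac1n\int\log\|T(\omega_0\cdots\omega_{n-1})\|\,d\nu$. We use the following standard results; see~\cite{DF,Dsurvey}.
\begin{itemize}
\item[(F1)] The spectrum $\Sigma$ of $H_\omega$ is the same for all $\omega\in\Omega$, and it has no isolated point.
\item[(F2)] (Johnson~\cite{John}) If there is $c>0$ with $\|T(w)\|\ge c\,e^{c|w|}$ for all factors $w$ of $\Omega$, then $E\notin\Sigma$.
\item[(F3)] (Oseledets) If $L(E)>0$, then for $\nu$-almost every $\omega$ there are linearly independent solutions $\psi^+$ and $\psi^-$ which tend to $0$ at $+\infty$ and at $-\infty$, respectively.
\item[(F4)] (Kotani~\cite{Kot}) If the sequences $(V(\omega_k))_k$ are not periodic, the set $\{E: L(E)=0\}$ has zero Lebesgue measure.
\item[(F5)] (Gordon; see~\cite{DP}) If the factor $[-\ell,2\ell]$ of $\omega$ has period $\ell$, then for every solution one of the vectors $U_\psi(-\ell)$, $U_\psi(\ell)$, $U_\psi(2\ell)$ has norm at least $\frac12\|U_\psi(0)\|$.
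\end{itemize}

The group $GL_2(\R)$ acts by isometries on the hyperbolic upper half-plane. A matrix of negative determinant acts by $z\mapsto(a\bar z+b)/(c\bar z+d)$. An involution of determinant $-1$ is the reflection in a geodesic line, and we use the same symbol for the reflection and the line. Two lines $R,R'$ are at distance $\delta>0$ exactly when $RR'$ is hyperbolic, and then $|\tr RR'|=2\cosh\delta$. If $J$ and $JX$ are reflections and $X$ is hyperbolic, the lines $JX^k$ are perpendicular to the axis of $X$ and follow one another along it in the order of $k\in\Z$.

When we say that a line lies \emph{on a side} of $R$, we include that its distance from $R$ is positive. The line $R$ \emph{separates} two lines if they lie on different sides of it. The \emph{diameter} of a finite family of lines is the largest distance between two of them.

\begin{lem}\label{l:convex}
Adding to a family a line which separates two of its members does not increase the diameter.
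\end{lem}

\begin{proof}
Let $R$ be the new line and $R'$ a member at positive distance from it. Some member $R''$ lies on the other side of $R$. Every path from $R'$ to $R''$ meets $R$, so $d(R',R)\le d(R',R'')$.
\end{proof}

\section{Confluent subshifts}

\begin{de}
A \emph{directive sequence} is a sequence $(x_n,t_n,s_n)_{n\ge0}$ of letters $x_n\in\A$ and positive integers $t_n,s_n$ such that $x_n\ne x_{n+1}$ and $s_n\le t_n+1$. It defines the morphisms
$$
\sigma_n(x_n)=x_n^{s_n},\qquad \sigma_n(b)=x_n^{t_n}b\quad(b\ne x_n).
$$
For a word $W$ put
$$
B_n(W)=\sigma_0\cdots\sigma_{n-1}(W),\qquad \Phi_n(W)=B_n(W)w_n,
$$
where $w_0=\varepsilon$ and $w_{n+1}=B_n(x_n)^{t_n}w_n$. Put also $\ell_n=|B_n(x_n)|$.
\end{de}

When $n$ is fixed we write $x,t,s$ for $x_n,t_n,s_n$. The map $W\mapsto\sigma_n(W)x^t$ commutes with reversal and preserves the prefix order; compare~\cite[Section~4]{AFMP}. Since $\Phi_{n+1}(W)=\Phi_n(\sigma_n(W)x^t)$, the same is true of every $\Phi_n$. In particular $\Phi_n$ maps palindromes to palindromes, and $w_n=\Phi_n(\varepsilon)$ is a prefix and a suffix of every $\Phi_n(W)$.

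Let $u=\lim w_n$. The set $\Omega$ of two-sided words whose factors occur in $u$ is called a \emph{confluent subshift}.

\begin{lem}\label{l:len}
We have $\ell_n\to\infty$ and $\ell_{n-1}\le|B_n(a)|\le|w_n|+1\le2\ell_n$ for every letter $a$ and every $n\ge1$.
\end{lem}

\begin{proof}
The word $B_n(a)$ begins with $B_{n-1}(x_{n-1})$, which gives the first inequality. The second follows by induction, because $s\ell_n\le t\ell_n+|w_n|+1$. Since $x_{n+1}\ne x_n$, we have $\ell_{n+1}\ge t_n\ell_n+\ell_{n-1}$, where $\ell_{-1}=1$. So $\ell_n\to\infty$, and
$$|w_n|=\sum_{k<n}t_k\ell_k\le\ell_n+\ell_{n-1}-2.\qedhere$$
\end{proof}

We have $u=B_n(u^{(n)})$, where $u^{(n)}$ is given by the shifted directive sequence and contains only the letters $x_k$, $k\ge n$. Every block $B_n(a)$ begins with the prefix of $u$ of length $\ell_{n-1}$, so $\Omega$ is minimal.

By compactness, every $\omega\in\Omega$ admits a sequence of words $\omega^{(n)}$ in the subshifts of $u^{(n)}$ such that $\omega^{(0)}=\omega$ and $\omega^{(n)}$ is a shift of $\sigma_n(\omega^{(n+1)})$. An occurrence of $W$ in $\omega^{(n)}$ gives an occurrence of $\Phi_n(W)$ in $\omega$, and this correspondence preserves inclusions. In $\omega^{(n)}$, each letter $b\ne x$ is preceded and followed by $x^t$. Consequently $x$ is never doubled in $\omega^{(n+1)}$, and the maximal runs of $x$ in $\omega^{(n)}$ have length $t$ or $t+s$.

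\begin{ex}\label{ex:class}
The directive sequences with $s_n=1$ give all aperiodic episturmian subshifts~\cite{DJP}. If moreover every letter occurs infinitely often, we get exactly the Arnoux--Rauzy subshifts. The choice $s_n=t_n+1$ gives the simple Toeplitz subshifts.

For a confluent Pisot number $\beta$ with $d_\beta(1)=t\cdots ts$ of length $m\ge2$, where $t\ge s\ge1$, the word $u_\beta$ is the fixed point of
$$
\varphi(a)=0^t(a+1)\quad(0\le a<m-1),\qquad \varphi(m-1)=0^s.
$$
Take $x_n=n\bmod m$, $t_n=t$, $s_n=s$, and let $\pi(a)=a+1\bmod m$. Then $\varphi^n=\sigma_0\cdots\sigma_{n-1}\pi^n$, so $u=u_\beta$. The Tribonacci word is the case $m=3$, $t=s=1$.
\end{ex}

\begin{lem}\label{l:branch}
If $\omega\in\Omega$ is a branch, then every $\omega^{(n)}$ is a branch, and $\Phi_n$ maps its central factors to central factors of $\omega$. Up to shift, $\Omega$ contains at most $\#\A+1$ branches.
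\end{lem}

\begin{proof}
One obtains $\omega^{(n+1)}$ from $\omega^{(n)}$ by erasing the runs $x^t$ and replacing the runs $x^{t+s}$ by $x$. This commutes with reversal, and the first claim follows by induction. Thus for each $n$ a branch has a central factor $\Phi_n(c)$ with $c\in\A\cup\{\varepsilon\}$. Among $\#\A+2$ branches, some two have the same $c$ for infinitely many $n$, and these two coincide up to shift.
\end{proof}

\section{Palindromes and reflections}

Let $P=[p,q]$ be an occurrence of a palindrome in $\omega$, with center $c$. On $P$, the mirror image of a solution is again a solution. This defines a linear involution $R_P$ of the plane of solutions by
\begin{equation}\label{e:R}
U_{R_P\psi}(k)=F\,U_\psi(2c-k)\qquad(p\le k\le q).
\end{equation}
It depends only on $c$. In the coordinates $U_\psi(p)$, its matrix is $FT(\omega_p\cdots\omega_{q-1})$. After a choice of basis we regard $R_P$ as a line in the hyperbolic plane, whose boundary consists of the solutions up to a factor. If $P\subset P'$, then~\eqref{e:R} shows that $R_{P'}R_PR_{P'}$ is the reflection attached to the mirror image of $P$ in $P'$.

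\begin{lem}\label{l:nest}
Let $\psi\ne0$ be a solution. Take it as the first basis vector, so that it is the boundary point $\infty$. Let $P_n$ be occurrences of palindromes which contain $0$, with centers $c_n$ such that $U_\psi(2c_n)\to0$.
\begin{itemize}
\item[(i)] The first column of $R_{P_n}$ is $O(\|U_\psi(2c_n)\|)$. For large $n$, the line $R_{P_n}$ is a half-circle of radius $r_n\to\infty$ centered at a point $o(r_n)$.
\item[(ii)] Let $P'_n\supset P_n$ be occurrences of palindromes with centers $c'_n$, such that $U_\psi(2c'_n)\to0$ and $U_\psi(2c'_n-2c_n)\to0$. Then the corresponding radii satisfy $r'_n/r_n\to\infty$. In particular $d(R_{P_n},R_{P'_n})\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
Write $R_{P_n}=\left(\begin{smallmatrix}e&K\\ \delta&-e\end{smallmatrix}\right)$, where $e^2+K\delta=1$. The first column represents $R_{P_n}\psi$, and $U_{R_{P_n}\psi}(0)=FU_\psi(2c_n)$. So $e,\delta\to0$, and $\delta\ne0$ for large $n$. The endpoints of the line are $(e\pm1)/\delta$. This proves (i), with $r_n=1/|\delta|$.

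For (ii), use primes for the entries of $R_{P'_n}$. The point $2c_n$ belongs to $P_n$, hence to $P'_n$. Applying~\eqref{e:R} twice gives
$$U_{R_{P_n}R_{P'_n}\psi}(0)=U_\psi(2c'_n-2c_n)\to0.$$
The first coordinate of $R_{P_n}R_{P'_n}\psi$ is $ee'+(1-e^2)\delta'/\delta$. Therefore $\delta'/\delta\to0$.
\end{proof}

We now introduce reflections which do not depend on $\omega$:
$$
J_n=FT(w_n),\qquad C_n(a)=FT(\Phi_n(a))=J_n\,T(B_n(a))\quad(a\in\A).
$$
These $\#\A+1$ lines form the \emph{configuration of level $n$}. For fixed $n$ put
$$
X=T(B_n(x)),\qquad Y_k=J_nX^k\quad(k\in\Z),
$$
so that $Y_0=J_n$ and $Y_1=C_n(x)$.

\begin{lem}\label{l:config}
\begin{itemize}
\item[(i)] One isometry maps $J_{n+1}$ to $Y_{-t}$, $C_{n+1}(x)$ to $Y_{s-t}$, and $C_{n+1}(b)$ to $C_n(b)$ for all $b\ne x$.
\item[(ii)] Let $b\ne x$, and let $P$ be an occurrence of $\Phi_{n+1}(b)=\Phi_n(x^tbx^t)$ in $\omega$. For $0\le i\le t$, let $P_i\subset P$ be the occurrence of $\Phi_n(x^i)$ given by the $i$ letters immediately before $b$. Then one isometry maps $R_P$ to $C_n(b)$ and every $R_{P_i}$ to $Y_{-i}$. The same holds if the $P_i$ are taken immediately after $b$.
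\end{itemize}
\end{lem}

\begin{proof}
Since $J_n$ and $J_nX$ are involutions, $J_nX=X^{-1}J_n$. The definitions give
\begin{gather*}
J_{n+1}=J_nX^t,\qquad C_{n+1}(x)=J_nX^{t+s},\\
C_{n+1}(b)=J_nX^t\,T(B_n(b))X^t=X^{-t}C_n(b)X^t.
\end{gather*}
Conjugation by $X^t$ proves (i). In coordinates at the left end of $P$, we have $R_P=C_{n+1}(b)$ and $R_{P_i}=X^{i-t}(J_nX^i)X^{t-i}=J_nX^{2t-i}$. The same conjugation proves (ii). The occurrences after $b$ are the mirror images in $P$ of those before $b$, so for them one first applies $R_P$.
\end{proof}

\section{Words that are not palindromic branches}

\begin{thm}\label{t:noev}
Let $\Omega$ be a confluent subshift and $V:\A\to\R$ any function. If $\omega\in\Omega$ is not an infinite palindromic branch, then for no $E\in\R$ does a non-zero solution tend to $0$ at both $+\infty$ and $-\infty$. In particular, $H_\omega$ has no eigenvalue.
\end{thm}

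\begin{proof}
Suppose that $\psi$ is such a solution. Since $\omega$ is not a branch, the centers of palindromes which contain $0$ tend to infinity in absolute value as their lengths grow. So Lemma~\ref{l:nest} applies to any nested palindromes containing $0$ whose lengths, and the distances between whose centers, tend to infinity.

The cuts of $\omega^{(n)}$ give occurrences of $w_n$ whose left ends are at most $|w_n|+1$ apart, by Lemma~\ref{l:len}. Hence for each $n$ we can choose a cut of $\omega^{(n)}$ whose occurrence $P_0$ of $w_n$ contains $0$.

Suppose that for infinitely many $n$ this cut lies between two letters $x=x_n$. We then have occurrences $\Phi_n(\varepsilon)\subset\Phi_n(x)\subset\Phi_n(xx)$, with consecutive centers $\ell_n/2$ apart. By Lemma~\ref{l:nest}, the three radii are strictly increasing for large $n$. This is impossible, because the first and the last palindrome have the same center.

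So for all large $n$ the cut is next to a letter $b\ne x$, which lies in a factor $x^tbx^t$. In the notation of Lemma~\ref{l:config} we have $0\in P_0\subset P_t\subset P$. The distances between consecutive centers are $t\ell_n/2$ and $|B_{n+1}(b)|/2$, and both tend to infinity. By Lemma~\ref{l:nest}, the three lines are nested half-circles whose mutual distances tend to infinity. By Lemma~\ref{l:config}(ii), for all large $n$,
\begin{equation}\label{e:sep}
Y_{-t}\text{ separates }Y_0\text{ from }C_n(b),\qquad\text{and}\qquad d(Y_{-t},C_n(b))\to\infty.
\end{equation}

Let $D_n$ be the diameter of the configuration of level $n$. By~\eqref{e:sep} and Lemma~\ref{l:convex}, adding $Y_{-t}$ to this configuration does not increase its diameter. Moreover $Y_0Y_{-t}=X^{-t}$ is hyperbolic, so the lines $Y_k$ follow one another in order. Since $-t<s-t\le1$, the line $Y_{s-t}$ either equals $Y_1$ or separates $Y_{-t}$ from $Y_1$. So we may add it as well.

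By Lemma~\ref{l:config}(i), the enlarged family contains an isometric copy of the configuration of level $n+1$. Thus $D_{n+1}\le D_n$ for all large $n$. But $D_{n+1}\ge d(Y_{-t},C_n(b))\to\infty$, a contradiction.
\end{proof}

\section{The measure of the spectrum}

In this section $\Omega$ is a confluent subshift such that the sequences $(V(\omega_k))_k$ are not periodic, and $\nu$ is an ergodic measure on $\Omega$. Then $\nu$ has no atoms, so the branches form a null set by Lemma~\ref{l:branch}.

\begin{lem}\label{l:side}
Let $L(E)>0$. For all large $n$, the lines $C_{n+1}(x_n)$ and $C_{n+1}(x_{n+1})$ lie on the same side of $J_{n+1}$.
\end{lem}

\begin{proof}
Write $b=x_{n+1}$. For an occurrence $P$ of $\Phi_{n+1}(b)$, let $P_t$ and $P_{t-1}$ be as in Lemma~\ref{l:config}(ii), taken before $b$. Denote the centers of $P,P_t,P_{t-1}$ by $c,j,z$. Then $c=j+\ell_{n+1}/2$ and $z=j+\ell_n/2$. Let $\Omega_n$ be the set of $\omega\in\Omega$ having such an occurrence with $j\le0\le c$.

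In $\omega^{(n+1)}$, one of any two consecutive letters is $b$. By Lemma~\ref{l:len}, two consecutive blocks have total length at most $4\ell_{n+1}$. For large $n$ the interval $[j,c]$ contains at least $\ell_{n+1}/3$ integers. Hence $\nu(\Omega_n)\ge1/12$ by the ergodic theorem.

For $\omega\in\Omega_n$ we have $0\in P_{t-1}\subset P_t\subset P$. Indeed, $P_{t-1}$ is $P_t$ with its first $\ell_n$ letters removed. The inequalities $|w_{n+1}|\ge2\ell_n-1$ and $|w_{n+1}|\ge\ell_{n+1}-1$ show that its left end is at most $j+\frac12$ and its right end at least $c-\frac12$. Both ends are integers.

Suppose that the lemma fails for an infinite set of $n$. A set of $\omega$ of measure at least $1/12$ lies in $\Omega_n$ for infinitely many of these $n$. Choose such an $\omega$ which is not a branch and satisfies (F3). Along these $n$ we have $j\to-\infty$, $c\to+\infty$ and $|z|\to\infty$. We may assume that $z$ has constant sign.

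Put $\psi^-$ at $\infty$ and $\psi^+$ at $0$. Lemma~\ref{l:nest}(i) for $\psi^-$ shows that $R_{P_t}$ is a half-circle of radius $r\to\infty$ centered at $o(r)$. The same lemma for $\psi^+$ shows that both endpoints of $R_P$ tend to $0$. So $R_P$ lies under $R_{P_t}$.

If $z\to+\infty$, then $R_{P_{t-1}}$ lies under $R_{P_t}$ for the same reason. If $z\to-\infty$, this follows from Lemma~\ref{l:nest}(ii) for $\psi^-$, since $2j-2z=-\ell_n\to-\infty$.

By Lemma~\ref{l:config}(ii), the lines $Y_{1-t}$ and $C_n(b)$ therefore lie on the same side of $Y_{-t}$. In particular $X$ is hyperbolic, and $Y_{s-t}$ lies on that side too. By Lemma~\ref{l:config}(i), this is the assertion that was supposed to fail.
\end{proof}

\begin{thm}\label{t:zero}
Let $\Omega$ be a confluent subshift and let the potentials $(V(\omega_k))_k$ be aperiodic. Then $L$ vanishes on $\Sigma$, and $\Sigma$ is a Cantor set of zero Lebesgue measure. The spectrum of $H_\omega$ is purely singular continuous for all $\omega\in\Omega$ outside at most $\#\A+1$ orbits.
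\end{thm}

\begin{proof}
Let $L(E)>0$. Choose $N$ such that the conclusion of Lemma~\ref{l:side} holds for $n\ge N-1$. We claim that for $n\ge N$, all the lines $C_n(a)$ with $a\in\{x_N,\dots,x_n\}$ lie on one side of $J_n$.

For $n=N$ this is part of Lemma~\ref{l:side}. Assume it for $n$. These lines include $Y_1$, so $X$ is hyperbolic and $Y_{-t}$ lies on the other side of $Y_0=J_n$. Hence all of them, and also $Y_{s-t}$, lie on one side of $Y_{-t}$. By Lemma~\ref{l:config}(i), the lines $C_{n+1}(a)$ with $a\in\{x_N,\dots,x_n\}$ lie on one side of $J_{n+1}$. Lemma~\ref{l:side} puts $C_{n+1}(x_{n+1})$ on the same side, which proves the claim.

Take $n$ so large that $\{x_N,\dots,x_n\}$ contains every letter of $u^{(n)}$. Let $\Pi$ be the closed half-plane bounded by $J_n$ which does not contain these lines. For each such letter $a$, the matrix $T(B_n(a))=J_nC_n(a)$ maps $\Pi$ into itself, at distance at least some $\delta>0$ from $\partial\Pi$. A product of $k$ such matrices therefore moves a fixed point of $\partial\Pi$ by at least $k\delta$. Its norm is at least a constant times $e^{k\delta/2}$.

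Up to a prefix and a suffix of bounded length, every factor of $\Omega$ is a concatenation of such blocks. So $E\notin\Sigma$ by (F2).

Thus $L=0$ on $\Sigma$. By (F4) and (F1), $\Sigma$ is a Cantor set of zero measure, and there is no absolutely continuous spectrum. Theorem~\ref{t:noev} and Lemma~\ref{l:branch} give the last statement.
\end{proof}

For simple Toeplitz subshifts, the statement on the measure of $\Sigma$ is due to Liu and Qu~\cite{LQ}; see also~\cite{GLNS}.

\section{Infinite palindromic branches of $u_\beta$}

\begin{thm}\label{t:beta}
Let $\beta$ be a non-integer confluent Pisot number and let $V$ be non-constant. For every $\omega$ in the subshift of $u_\beta$, the operator $H_\omega$ has purely singular continuous spectrum, supported on a Cantor set of zero Lebesgue measure.
\end{thm}

\begin{proof}
We use the directive sequence of Example~\ref{ex:class}. The letter frequencies of $u_\beta$ are proportional to $1,\beta^{-1},\dots,\beta^{1-m}$. They are rationally independent, because $\beta$ has degree $m$~\cite{Brauer}. So each value of $V$ has irrational frequency, and the potential is aperiodic. By Theorems~\ref{t:noev} and~\ref{t:zero}, it remains to exclude an eigenfunction $\psi\in\ell^2(\Z)$ when $\omega$ is a branch. We may assume that its center $\mu$ is $0$ or $\frac12$.

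\emph{The center of $\omega^{(n)}$.}
Suppose that this center lies in a run $x^r$ with $r\ge3$. By Lemma~\ref{l:branch}, $\Phi_n(x^r)$ is a central factor of $\omega$. It has period $\ell_n$ and length at least $3\ell_n+|w_n|$. The difference $|w_k|-|B_k(a)|$ does not change at a step with $x_k\ne a$. Since $s\le t$, it is at least $|w_k|$ after a step with $x_k=a$. Thus $|w_n|-\ell_n\ge|w_{n-m}|\to\infty$, and for large $n$ the periodic factor contains $[-2\ell_n,2\ell_n]$. By (F5), this can happen only for finitely many $n$.

The center changes from level $n$ to level $n+1$ as follows.
\begin{itemize}
\item A letter other than $x$ remains the center.
\item The middle of a run $x^t$ becomes a cut.
\item The middle of a run $x^{t+s}$ becomes the letter $x$.
\end{itemize}
Call $n$ a \emph{cut level} if the center of $\omega^{(n)}$ is a cut. This cut then lies between two letters $x_n$. Each letter equals $x_n$ for infinitely many $n$, so the center is in a run of $x_n$ infinitely often. As this run eventually has length at most $2$, only two cases remain:
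\begin{itemize}
\item $t=2$, and all large $n$ are cut levels;
\item $t=s=1$, and the large cut levels form a progression of difference $m+1$.
\end{itemize}
In both cases, at a large cut level $n$, the word to the right of the center of $\omega^{(n)}$ begins with $xyx$, where $y=x_{n+1}$.

\emph{Three traces.}
At such a level put $X=T(B_n(x))$, $Y=T(B_n(y))$ and
$$
\tau_n=\tr X,\qquad p_n=\tr XY,\qquad z_n=\tr X^2Y.
$$
Consider the occurrences $\Phi_n(\varepsilon)\subset\Phi_n(x)\subset\Phi_n(xyx)$ which start from the center. They contain $0$. In coordinates at their common left end, their reflections are $R=J_n$, $R'=J_nX$ and $R''=J_nXYX$. Hence
$$\tau_n=\tr RR',\qquad z_n=\tr RR'',\qquad p_n=\tr R'R''.$$
Lemma~\ref{l:nest}(ii) gives $|p_n|\to\infty$.

As a map on solutions, $R$ is the reflection about $\mu$, for every $n$. Two square summable solutions are proportional, so $R\psi=\pm\psi$. In a basis of eigenvectors of $R$ beginning with $\psi$, the traces $\tau_n$ and $z_n$ are $\pm2$ times the upper left entries of $R'$ and $R''$. By Lemma~\ref{l:nest}(i), each of these two sequences is bounded by a constant times the values of $\|U_\psi\|$ at distinct points. Summing over the cut levels, we get
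\begin{equation}\label{e:sum}
\sum(\tau_n^2+z_n^2)<\infty.
\end{equation}

\emph{A recurrence.}
Let $q_n=\tr X^{-1}Y$. The Cayley--Hamilton theorem gives $z_n=\tau_np_n-\tr Y$ and $q_n=\tau_n\tr Y-p_n$, so
\begin{equation}\label{e:rec}
(1-\tau_n^2)\,p_n=-q_n-\tau_nz_n.
\end{equation}
Write $W_k=B_k(x_k)$ and $k=n-m$. Then
$$
B_n(x)=W_{n-1}^t\cdots W_{k+2}^t\,W_{k+1}^tW_k^s,\qquad
B_n(y)=W_{n-1}^t\cdots W_{k+2}^t\,W_{k+1}^s.
$$
It follows that $q_n=\tr T(W_k^sW_{k+1}^{t-s})$. Since $W_{k+1}=W_k^tB_k(x_{k+1})$, we obtain
$$
q_n=\begin{cases}
p_{k-1}&\text{if }t=s=1,\\
\tau_kz_k-p_k&\text{if }t=2,\ s=1,\\
\tau_k^2-2&\text{if }t=s=2.
\end{cases}
$$
In each case the index on the right is a cut level. By~\eqref{e:sum}, the product $\prod(1-\tau_n^2)^{-1}$ over the large cut levels converges, and so does $\sum|\tau_nz_n|$. Hence~\eqref{e:rec} shows that $p_n$ is bounded. This contradicts $|p_n|\to\infty$.
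\end{proof}

\section{Palindromic branches with an eigenvalue}

Let $G=n_1n_2\cdots$ be an infinite word whose letters are positive integers, called \emph{gaps}. Define a symmetric potential $v_G$ by $v_G(k)=\lambda$ for $k=0,\pm n_1,\pm(n_1+n_2),\dots$, and $v_G(k)=0$ otherwise. We consider the fixed points $G_1=\lim\theta_1^n(4)$ and $G_2=\lim\theta_2^n(3)$ of the substitutions
$$
\begin{array}{llll}
\theta_1:&4\mapsto4342434,&3\mapsto43434,&2\mapsto434,\\
\theta_2:&3\mapsto3131313,&1\mapsto4,&4\mapsto313131313.
\end{array}
$$

Both can be generated by the following steps on triples of elements of a free group:
$$
\begin{array}{ll}
\text{(a)}&(Y,Z,Q)\mapsto(YZY,\ Y^{-1},\ Q),\\
\text{(b)}&(Y,Z,Q)\mapsto(YZY,\ Q,\ YZYZY),\\
\text{(c)}&(Y,Z,Q)\mapsto(YZY,\ Q,\ Y).
\end{array}
$$
The cycle (b),(c) maps the triple $(4,3,2)$ to its image under $\theta_1$. The cycle (a),(a),(b) maps $(3,1,4)$ to its image under $\theta_2$.

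Repeating the cycle, we get triples $(Y_k,Z_k,Q_k)$ in which the $Y_k$ are longer and longer palindromic prefixes of $G_1$, respectively $G_2$. Each $Q_k$ is a palindrome. Each $Z_k$ is a palindrome, or the inverse of a palindromic prefix of $Y_k$.

\begin{prop}\label{p:ev}
For all sufficiently large $\lambda$, the Schr\"odinger operators with potentials $v_{G_1}$ and $v_{G_2}$ have an eigenvalue.
\end{prop}

\begin{proof}
Let $E=2\cosh\gamma$ with $\gamma>0$. At a site $k$ with $v_G(k)=\lambda$, describe a solution by the vector $\bigl(\psi(k),\frac12(\psi(k+1)-\psi(k-1))\bigr)$. The transfer matrix across a gap $n$ is
$$
\begin{pmatrix}1&0\\-\lambda/2&1\end{pmatrix}
\begin{pmatrix}\cosh n\gamma&\sinh n\gamma/\sinh\gamma\\ \sinh\gamma\sinh n\gamma&\cosh n\gamma\end{pmatrix}
\begin{pmatrix}1&0\\-\lambda/2&1\end{pmatrix}.
$$
It has determinant $1$ and the form $\left(\begin{smallmatrix}e&K\\ *&e\end{smallmatrix}\right)$, where
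\begin{equation}\label{e:init}
e_n=e^{-n\gamma}+y\sinh n\gamma,\qquad y=1-\frac{\lambda}{2\sinh\gamma},\qquad K_n=\frac{\sinh n\gamma}{\sinh\gamma}.
\end{equation}

We denote a word of gaps and its transfer matrix by the same letter, and its entries by $e_W$ and $K_W$. With $g=\tr YZ$, the Cayley--Hamilton theorem gives
\begin{equation}\label{e:CH}
YZY=gY-Z^{-1},\qquad YZYZY=g\,YZY-Y.
\end{equation}
So all our matrices have equal diagonal entries. Inversion preserves $e$ and changes the sign of $K$. For a triple $(Y,Z,Q)$ put
$$
\Delta=\log|K_Y/K_Z|,\qquad \Gamma=\log|K_Y/K_Q|.
$$

\emph{The effect of one step.}
Let $\eta=1/10$, and suppose that $|e_Y|,|e_Z|\le\eta$ and $\Delta\ge10$. We have
$$
g=2e_Ye_Z-(1-e_Z^2)\frac{K_Y}{K_Z}-(1-e_Y^2)\frac{K_Z}{K_Y}.
$$
By this formula and~\eqref{e:CH}, each of the numbers
$$\log|g|,\qquad \log|K_{YZY}/K_Y|,\qquad \log|K_{YZYZY}/K_{YZY}|$$
is within $1/10$ of $\Delta$. Hence, with errors at most $1/10$ in each coordinate, the steps replace $(\Delta,\Gamma)$ by
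$$
\text{(a) }(\Delta,\ \Delta+\Gamma),\qquad \text{(b) }(\Delta+\Gamma,\ -\Delta),\qquad \text{(c) }(\Delta+\Gamma,\ \Delta).
$$

The cycle of $\theta_1$ gives $(\Gamma,\Delta+\Gamma)$, with errors at most $0.3$. It preserves the conditions $\Delta\ge20$, $\Gamma\ge\Delta+1$, and it increases $\Delta$ by at least $0.7$.

The cycle of $\theta_2$ gives $(3\Delta+\Gamma,-\Delta)$, with errors at most $0.6$. It preserves the conditions $\Delta\ge20$, $\Gamma\ge-2\Delta/3$, and it at least doubles $\Delta$.

Suppose that these conditions hold initially and that $|e_Y|,|e_Z|\le\eta$ before every step. Then $\Delta\ge10$ before every step, $\Gamma\ge10$ before every step (b), and
\begin{equation}\label{e:conv}
\sum_k\exp(-\Delta_k)<\infty.
\end{equation}

\emph{The choice of the energy.}
We construct nested compact intervals $I_k$ of values of $\gamma$, such that the $k$-th triple has the following properties on $I_k$:
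\begin{itemize}
\item[(1)] $|e_Y|,|e_Z|\le\eta$, and $e_Y$ takes both values $\pm\eta$;
\item[(2)] $|e_Q|\le\eta$ at every point where $|e_Y|\le2\eta/|g|$.
\end{itemize}

Let $\sinh\gamma_0=\lambda/2$, with $\lambda$ large. We have $y\le-1$ at $\gamma_0/2$ and $y\ge\frac12$ at $2\gamma_0$. By~\eqref{e:init}, there is an interval $I_0\subset[\gamma_0/2,2\gamma_0]$ on which $e_Y$ has range $[-\eta,\eta]$. On $I_0$, the pair $(\Delta,\Gamma)$ is $(\gamma,2\gamma)+o(1)$ for $\theta_1$ and $(2\gamma,-\gamma)+o(1)$ for $\theta_2$. So the conditions above hold.

By~\eqref{e:init}, $e_n=O(\exp(-\gamma))$ on $I_0$ for every gap $n$ shorter than $Y$. This gives (1) and (2), except for (2) in the case of $\theta_2$, where $Y=3$ and $Q=4$. There the inequality $|e_3|\le2\eta/|g|$ implies $y=O(\exp(-5\gamma))$, and so $e_4=O(\exp(-\gamma))$.

Suppose that $I_k$ is given, and use primes for the next triple. We have $e_{Y'}=ge_Y-e_Z$, and $g$ is large and of constant sign on $I_k$. So $e_{Y'}$ takes values above $\eta$ and below $-\eta$. Choose $I_{k+1}\subset I_k$ on which its range is $[-\eta,\eta]$.

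On $I_{k+1}$ we have $|e_Y|\le2\eta/|g|$, hence $|e_Q|\le\eta$. This gives (1) for the new triple, and also (2) after a step (a) or (c). After a step (b) we have $|g'|\ge4|g|$, because $\Gamma\ge10$. Wherever $|e_{Y'}|\le2\eta/|g'|$, formula~\eqref{e:CH} then gives
$$
|e_{Q'}|=|ge_{Y'}-e_Y|\le\frac{2\eta|g|}{|g'|}+\frac{2\eta}{|g|}\le\eta.
$$
This completes the construction. Fix $\gamma\in\bigcap I_k$.

\emph{Square summability.}
For a word of gaps $W$ with $K_W\ne0$, a solution along $W$ is determined by its values $\psi_L,\psi_R$ at the two ends. Let $m_W$ be the least constant such that its $\ell^2$ norm along $W$ is at most $m_W(|\psi_L|+|\psi_R|)$.

Consider $W=YZY$. Let $\psi_1$ be the value at the end of the prefix $Y$, and $\psi_2$ the value at the beginning of the suffix $Y$. Then
$$
K_W\psi_1=(e_YK_Z+e_ZK_Y)\psi_L+K_Y\psi_R,
$$
as one checks on the solutions which vanish at one end. The symmetric formula holds for $\psi_2$. Hence $|\psi_1|,|\psi_2|\le2\exp(-\Delta)(|\psi_L|+|\psi_R|)$.

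The word $W$ is covered by the two copies of $Y$, together with $Z$ when $Z$ is not an inverse. So $m_W$ is at most $1+8\exp(-\Delta)$ times the largest constant of these pieces. The same argument applies to $YZYZY=Y'Y^{-1}Y'$, which is covered by two copies of $Y'$. By~\eqref{e:conv}, the constants $m_{Y_k}$ are bounded.

Now take the solution with vector $(1,0)$ at the origin. It is even. Its values at the two ends of the prefix $Y_k$ are $1$ and $e_{Y_k}$, so its norm along $Y_k$ is at most $(1+\eta)m_{Y_k}$. It is therefore square summable.
\end{proof}

\begin{thm}\label{t:ex}
For all sufficiently large $\lambda$ the following hold.
\begin{itemize}
\item[(i)] Let $\Omega$ be the Arnoux--Rauzy subshift with $x_0x_1\cdots=120102\,120102\cdots$ and $t_n=s_n=1$. Let $V(0)=V(1)=0$ and $V(2)=\lambda$. Then $H_\omega$ has an eigenvalue for some branch $\omega\in\Omega$.
\item[(ii)] Let $\alpha=(9-\sqrt{21})/6$ and $I=[-1/\sqrt{21},1/\sqrt{21})\subset\R/\Z$. The Schr\"odinger operator with potential $\lambda\chi_I(k\alpha)$ has an eigenvalue.
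\end{itemize}
\end{thm}

\begin{proof}
(i) The word $u^{(2)}$ is directed by the periodic sequence $010\,212\cdots$. It is the fixed point of
$$\zeta:\ 0\mapsto0100102,\quad 1\mapsto01001,\quad 2\mapsto010.$$
We have $\zeta(a)\,010=010\,\theta(a)$, where
$$\theta:\ 0\mapsto0102010,\quad 1\mapsto01010,\quad 2\mapsto010.$$
So $\zeta$ and $\theta$ generate the same subshift. It contains the factor $00$, hence all the palindromes $\theta^n(0)\theta^n(0)$, hence the branch whose right half is $\lim\theta^n(0)$.

The blocks $B_2(0)=1210$, $B_2(1)=121$ and $B_2(2)=12$ each contain one letter $2$, in the second position. The image of the above branch under $B_2$ is thus a branch of $\Omega$ centered at a letter $2$. The gaps between its letters $2$ are obtained by renaming $0,1,2$ as $4,3,2$, which turns $\theta$ into $\theta_1$. Its potential is therefore $v_{G_1}$.

(ii) We have $\alpha\equiv-(a+b)$ and $3\alpha\equiv b+c$ modulo $1$, where
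$$
a=\frac{25\sqrt{21}}{42}-\frac52,\qquad b=2-\frac{3\sqrt{21}}7,\qquad c=\frac12-\frac{\sqrt{21}}{14},
$$
and $a+b+c=|I|<\operatorname{dist}(2\alpha,\Z)$. So the first return map of the rotation to $I$ reverses the order of three consecutive intervals of lengths $a,b,c$. Their return times are $3,4,1$. The point $0$ lies in the first interval, since $a>|I|/2$.

Identify $I$ with $[0,a+b+c)$, and induce on the concentric interval $[c,a+b)$. Put $h=a-c$ and $f=c-3h$, so that $0<f<h$. A point $\xi\in[h,a)$ moves to the third interval and then to $\xi-h$. Hence the intervals $[c,4h)$, $[4h,a)$ and $[a,a+b)$ return with the itineraries $(31)^33$, $(31)^43$ and $4$, and their images come in reverse order. Their lengths are
$$
(h-f,\ f,\ b)=\frac{5-\sqrt{21}}2\,(a,b,c).
$$
The induced map is thus a copy of the original one, rescaled about the midpoint of $I$, and the substitution relating the two is $\theta_2$. The itinerary of the midpoint is therefore $G_2$. No point $k\alpha$ is an endpoint of $I$, so the potential is symmetric and equals $v_{G_2}$.

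Both statements now follow from Proposition~\ref{p:ev}.
\end{proof}

\section{Conclusions}

The Sturmian theorem on the measure of the spectrum holds for all aperiodic Arnoux--Rauzy potentials. The theorem on the absence of eigenvalues holds outside finitely many orbits, and Theorem~\ref{t:ex} shows that this restriction is needed. Palindromes thus have two opposite effects. Those with distant centers prevent a solution from decaying, while a symmetry of the whole word can support an eigenfunction. For the simple Parry numbers whose words have infinitely many palindromes, this second effect never occurs.

We do not know how to read from a general directive sequence whether one of its branches has an eigenvalue for some $V$. Our arguments also use that the potential inherits the palindromes of the word. They do not cover potentials which depend in a non-symmetric way on several consecutive letters.

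\begin{thebibliography}{99}
\bibitem{AFMP} P. Ambro\v z, Ch. Frougny, Z. Mas\'akov\'a, E. Pelantov\'a, Palindromic complexity of infinite words associated with simple Parry numbers, Ann. Inst. Fourier 56 (2006).
\bibitem{AR} P. Arnoux, G. Rauzy, Repr\'esentation g\'eom\'etrique de suites de complexit\'e $2n+1$, Bull. Soc. Math. France 119 (1991).
\bibitem{AD} A. Avila, V. Delecroix, Some monoids of Pisot matrices, in: New Trends in One-Dimensional Dynamics, Springer, 2019.
\bibitem{BIST} J. Bellissard, B. Iochum, E. Scoppola, D. Testard, Spectral properties of one-dimensional quasi-crystals, Comm. Math. Phys. 125 (1989).
\bibitem{Brauer} A. Brauer, On algebraic equations with all but one root in the interior of the unit circle, Math. Nachr. 4 (1951).
\bibitem{BHM} X. Bressaud, P. Hubert, A. Maass, Persistence of wandering intervals in self-similar affine interval exchange transformations, Ergodic Theory Dynam. Systems 30 (2010).
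\bibitem{CG} R. Camelier, C. Gutierrez, Affine interval exchange transformations with wandering intervals, Ergodic Theory Dynam. Systems 17 (1997).
\bibitem{Dpd} D. Damanik, Uniform singular continuous spectrum for the period doubling Hamiltonian, Ann. Henri Poincar\'e 2 (2001).
\bibitem{Dsurvey} D. Damanik, Strictly ergodic subshifts and associated operators, Proc. Sympos. Pure Math. 76, Part 2, AMS, 2007.
\bibitem{DF} D. Damanik, J. Fillman, One-Dimensional Ergodic Schr\"odinger Operators I. General Theory, AMS, 2022.
\bibitem{DKL} D. Damanik, R. Killip, D. Lenz, Uniform spectral properties of one-dimensional quasicrystals, III. $\alpha$-continuity, Comm. Math. Phys. 212 (2000).
\bibitem{DLq} D. Damanik, D. Lenz, Uniform spectral properties of one-dimensional quasicrystals, IV. Quasi-Sturmian potentials, J. Anal. Math. 90 (2003).
\bibitem{DL} D. Damanik, D. Lenz, Zero-measure Cantor spectrum for Schr\"odinger operators with low-complexity potentials, J. Math. Pures Appl. 85 (2006).
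\bibitem{DZ} D. Damanik, L. Q. Zamboni, Combinatorial properties of Arnoux--Rauzy subshifts and applications to Schr\"odinger operators, Rev. Math. Phys. 15 (2003).
\bibitem{DM} C. Dasgupta, S. Ma, Low-temperature properties of the random Heisenberg antiferromagnetic chain, Phys. Rev. B 22 (1980).
\bibitem{DP} F. Delyon, D. Petritis, Absence of localization in a class of Schr\"odinger operators with quasiperiodic potential, Comm. Math. Phys. 103 (1986).
\bibitem{DJP} X. Droubay, J. Justin, G. Pirillo, Episturmian words and some constructions of de Luca and Rauzy, Theoret. Comput. Sci. 255 (2001).
\bibitem{GLNS} R. Grigorchuk, D. Lenz, T. Nagnibeda, D. Sell, Subshifts with leading sequences, uniformity of cocycles and spectra of Schreier graphs, Adv. Math. 407 (2022).
\bibitem{HKS} A. Hof, O. Knill, B. Simon, Singular continuous spectrum for palindromic Schr\"odinger operators, Comm. Math. Phys. 174 (1995).
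\bibitem{JS} S. Jitomirskaya, B. Simon, Operators with singular continuous spectrum, III. Almost periodic Schr\"odinger operators, Comm. Math. Phys. 165 (1994).
\bibitem{John} R. Johnson, Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients, J. Differential Equations 61 (1986).
\bibitem{Kam} M. Kaminaga, Absence of point spectrum for a class of discrete Schr\"odinger operators with quasiperiodic potential, Forum Math. 8 (1996).
\bibitem{Kot} S. Kotani, Jacobi matrices with random potentials taking finitely many values, Rev. Math. Phys. 1 (1989).
\bibitem{LQ} Q.-H. Liu, Y.-H. Qu, Uniform convergence of Schr\"odinger cocycles over simple Toeplitz subshift, Ann. Henri Poincar\'e 12 (2011).
\bibitem{Suto} A. S\"ut\H{o}, Singular continuous spectrum on a Cantor set of zero Lebesgue measure for the Fibonacci Hamiltonian, J. Stat. Phys. 56 (1989).
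\end{thebibliography}

\end{document}
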